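\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\ZZ{\mathcal Z}\def\LL{\mathcal L}\def\RR{\mathcal R}\def\PP{\mathcal P}
\def\DD{\mathcal D}\def\GG{\mathcal G}\def\II{\mathcal I}\def\EE{\mathbb E}
\def\one{\mathbf 1}\def\Is{Z_{\rm Is}}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Universal torus partition function and sharp finite size corrections in non solvable Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We perturb the two-dimensional Ising model by a weak, even, translation invariant interaction of finite range, with no condition on its sign or its symmetries. We prove that at the critical point the partition function on a torus, divided by its extensive factor, is asymptotic to the modular invariant partition function of the $c=1/2$ Conformal Field Theory. The estimate is uniform over all tori, and the error in the pressure is $O(\ell^{-4})$, where $\ell$ is the length of the shortest period. This order is optimal. We also obtain the universal finite size scaling function around the critical point, and the dimension $1/8$ from the gap of the transfer matrix. The proof combines a renormalization group analysis, in which the plane and the torus are treated in the same Banach space, with an inequality that controls the fermionic zero modes without using positivity.
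\end{abstract}

\tableofcontents

\section{Introduction and main results}

Conformal Field Theory (CFT) predicts how a critical two-dimensional system responds to the size and shape of its container. On an infinite cylinder of circumference $\ell$, the pressure should exceed its bulk value by $\pi c/(6\ell^2)$, where $c$ is the central charge \cite{A,BCN}. This is a degenerate case of a more detailed prediction. On a large torus the partition function, stripped of its extensive factor, should converge to a modular invariant function of the shape, which encodes all the scaling dimensions of the theory \cite{Ca86}. Near the critical point the limit should be a universal function of the ratio between the size and the correlation length \cite{PF}. For the nearest neighbor Ising model these statements follow from the exact solution \cite{FF,IH,HH}; see \cite{KSW} for dimer models on tori of general shape.

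Without an exact solution much less is known. Giuliani and Mastropietro \cite{GM} proved the formula on the infinite cylinder, with $c=1/2$ and an error $o(\ell^{-2})$, for weak perturbations by a \emph{ferromagnetic, rotation invariant pair} interaction. They conjectured that the sign condition is unnecessary. Their work uses the fermionic renormalization group approach of \cite{PS,GGM}, which was later extended to energy correlations in cylinders \cite{AGG} and to boundary spin correlations \cite{CGG}. Recently, conformal universality of the bulk spin and energy correlations, in simply connected domains and in the plane, was obtained by a different method for weak square-symmetric perturbations of either sign \cite{OA}. These later theorems concern correlation functions. For the partition function we know of no improvement on \cite{GM}.

In this paper we establish the predictions on the torus for all weak even interactions of finite range. Let $\Gamma\subset\mathbb Z^2$ be a subgroup of rank two and $\Lambda=\mathbb Z^2/\Gamma$. Let $\ell$ be the Euclidean length of the shortest nonzero vector of $\Gamma$, and put $L=|\Lambda|/\ell$ and $N=L/\ell$. Given a character $\varepsilon:\Gamma\to\{\pm1\}$, we consider spins $\sigma_x=\pm1$ with $\sigma_{x+\gamma}=\varepsilon(\gamma)\sigma_x$, and the Hamiltonian
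\begin{equation}\label{H}
H=-\sum_{x\in\Lambda}\Big[\sum_{i=1,2}J_i\,\sigma_x\sigma_{x+\mathbf e_i}+\lambda\sum_Xv(X)\prod_{y\in X}\sigma_{x+y}\Big].
\end{equation}
Here $J_1,J_2>0$, $X$ runs over a finite family of finite subsets of $\mathbb Z^2$ of even cardinality, and the $v(X)$ are arbitrary real numbers. We write $\ZZ^\varepsilon_\beta(\Lambda)=\sum_\sigma e^{-\beta H}$, and omit $\varepsilon$ for periodic boundary conditions, $\varepsilon=\one$. The pressure is $p(\beta)=\lim|\Lambda|^{-1}\log\ZZ_\beta(\Lambda)$, and $\beta_0$ is the critical point at $\lambda=0$.

In the absence of symmetries, the conformal structure of the limit is itself renormalized. For $\im\omega>0$ put $x^\omega=(x_1+\omega x_2)/\sqrt{\im\omega}\in\mathbb C$. If $\gamma_1,\gamma_2$ is a positively oriented basis of $\Gamma$, the modulus of $\Lambda$ is $\tau=\gamma_2^\omega/\gamma_1^\omega$. The partition function of the Ising CFT is
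\[
\Is(\tau)=\frac{|\theta_2(\tau)|+|\theta_3(\tau)|+|\theta_4(\tau)|}{2|\eta(\tau)|},
\]
where $\theta_i$ and $\eta$ are the functions of Jacobi and Dedekind. It does not depend on the basis.

\begin{theorem}\label{thm1}
Given $J_1,J_2,v$, there are $\lambda_0,C>0$ and real analytic functions $\beta_c(\lambda)$, $\omega(\lambda)$, with $\beta_c(0)=\beta_0$ and $\omega(0)=i\sinh(2\beta_0J_1)$, such that for $|\lambda|<\lambda_0$ and for every torus $\Lambda$
\begin{equation}\label{main}
\Big|\log\ZZ_{\beta_c}(\Lambda)-p(\beta_c)|\Lambda|-\log\Is(\tau)\Big|\le C\,\frac{|\Lambda|}{\ell^4}.
\end{equation}
If $H$ is invariant under rotations by $\pi/2$, then $\omega=i$.
\end{theorem}

At fixed shape, Eq.\eqref{main} gives convergence to $\Is(\tau)$ at rate $\ell^{-2}$. For $\Gamma=\ell\mathbb Z\times L\mathbb Z$ it gives
\begin{equation}\label{strip}
\lim_{L\to\infty}\frac{\log\ZZ_{\beta_c}(\Lambda)}{\ell L}=p(\beta_c)+\frac{\pi c}{6}\,\frac{\im\omega}{\ell^2}+O(\ell^{-4}),\qquad c=\frac12 .
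\end{equation}
This contains the theorem of \cite{GM} and proves its conjectured extension to $\lambda<0$. The error cannot be improved. Indeed, for $\lambda=0$ and $J_1=J_2$ the left side of Eq.\eqref{strip} is a constant plus $(2\ell)^{-1}\sum_{n=0}^{\ell-1}\operatorname{arccosh}\big(2-\cos\frac{(2n+1)\pi}{\ell}\big)$, and by the Euler--Maclaurin formula the next term is $7\pi^3/(1440\,\ell^4)$; see also \cite{IH}.

Our second result covers a full neighborhood of $\beta_c$ and all four boundary conditions. For a character $\alpha:\Gamma\to\{\pm1\}$ and real $M\ne0$, the partition function of a continuum Majorana fermion of mass $M$ is
\begin{equation}\label{z}
\begin{split}
z_\alpha(M)&=\pm\exp\Big(-\frac12\int_0^\infty\Theta_\alpha(s)\frac{ds}s\Big),\\
\Theta_\alpha(s)&=\frac{|\Lambda|}{4\pi s}\sum_{\gamma\in\Gamma\setminus\{0\}}\alpha(\gamma)\,e^{-M^2s-|\gamma^\omega|^2/(4s)} .
\end{split}
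\end{equation}
The sign is $-\operatorname{sgn}M$ if $\alpha=\one$, and $+$ otherwise. We define $z_\alpha(0)$ by continuity. Besides $\alpha$, the number $z_\alpha(M)$ depends only on $\tau$ and $M\sqrt{|\Lambda|}$.

\begin{theorem}\label{thm2}
For $|\lambda|<\lambda_0$ there are $\mathfrak m(\lambda)>0$ and $\delta_0,c'>0$ with the following property. For every $R$ there is $C_R$ such that, if $N\le R$, $|\beta-\beta_c|\le\delta_0$ and $M=\mathfrak m\,(\beta-\beta_c)$, then for all $\varepsilon$
\[
\Big|e^{-p(\beta)|\Lambda|}\ZZ^\varepsilon_\beta(\Lambda)-\Big(\frac12\sum_\alpha z_\alpha(M)-z_\varepsilon(M)\Big)\Big|\le C_R\,(\ell^{-2}+|M|)\,e^{-c'|M|\ell}.
\]
\end{theorem}

The right side is $O(1/\ell)$ uniformly in $\beta$. Thus the scaling function of the nearest neighbor model \cite{FF,HH} is universal, up to the metric factors $\omega$ and $\mathfrak m$. The theorem also characterizes $\beta_c$: on large square tori $e^{-p|\Lambda|}\ZZ_\beta$ tends to $1$ for $\beta_c-\delta_0\le\beta<\beta_c$, and to $2$ for $\beta_c<\beta\le\beta_c+\delta_0$.

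Finally, let $T$ be the transfer matrix at $\beta_c$ on the cylinder of circumference $\ell$. It acts on the configurations of a fixed number of consecutive rows and commutes with the spin flip. Let $\mathsf r_+$ and $\mathsf r_-$ be its spectral radii on even and odd functions.

\begin{corollary}\label{cor}
Let $|\lambda|<\lambda_0$.

(a) As $\ell\to\infty$, $\displaystyle\ \log\frac{\mathsf r_+}{\mathsf r_-}=\frac{2\pi\im\omega}{\ell}\cdot\frac18+O(\ell^{-2}\log^4\ell)$.

(b) Suppose that each $X$ lies in two adjacent rows and that $H$ is invariant under $x_2\to-x_2$, so that $T$ can be taken symmetric. Order its eigenvalues as $|\mathsf t_0|\ge|\mathsf t_1|\ge\cdots$. Then, for each $n$, $\frac{\ell}{2\pi\im\omega}\log|\mathsf t_0/\mathsf t_n|$ converges to the $n$-th term of the list $0,\frac18,1,\frac98,\frac98,2,\dots$ of the scaling dimensions of the Ising CFT, counted with multiplicity.
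\end{corollary}

These are the relations between gaps and dimensions predicted in \cite{Ca84,Ca86}. We do not claim that the error in (a) is optimal. The smallness of $\lambda$ cannot be dropped in the class \eqref{H}: a suitable $\lambda v$ cancels the nearest neighbor bonds and leaves two independent Ising models on the diagonal sublattices, for which $c=1$. We do not know how to treat ferromagnetic pair interactions of arbitrary strength, and we do not address the $c=1$ models mentioned in \cite{GM}.

\medskip

As in \cite{PS,GGM,GM}, we write the partition function as a combination of four Grassmann integrals, and we use the fact that the quartic interaction of a Majorana field is irrelevant. Three further ingredients are needed.
\begin{enumerate}
\item We tune all the quadratic terms with at most two derivatives, and we Wick order the effective potentials, as in \cite{Sa}. The linearized flow is then the identity, and the potential at length $\rho$ is $O(\rho^{-2})$ with no loss in the exponent.
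\item We represent the effective potentials on the torus by kernels on $\mathbb Z^2$. The torus then enters only through the loop lines of the expansion, and no localization at finite volume is needed.
\item The integrals that are periodic along the short direction have soft modes, and one of them has a zero mode. In \cite{GM} the latter is discarded by means of a ferromagnetic inequality. We estimate these integrals directly, uniformly in the aspect ratio, by the maximum principle.
\end{enumerate}
The norms and the determinant estimates are variants of standard ones \cite{GK,Le,GMR}. A zero mode also arises for interacting dimers on square tori, where it is handled in a different way \cite{GMT}.

Section \ref{sec2} treats the nearest neighbor model and introduces the Gaussian reference models. Section \ref{sec3} contains the renormalization group analysis and the proofs of the main results. The zero mode inequality is proved in Section \ref{sec4}, and the Gaussian asymptotics in Appendix \ref{app}.

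\section{The nearest neighbor model and the reference Gaussian integrals}\label{sec2}

From now on $C,c$ are positive constants that do not depend on the torus or on the scale. We assume $\ell\ge\ell_0$, with $\ell_0$ large. For smaller $\ell$ both theorems follow by enlarging the constants, since all the terms in Eq.\eqref{main} are $O(|\Lambda|)$, and only finitely many such tori have $N\le R$.

We take $\gamma_1$ to be a shortest vector of $\Gamma$, so that $\im\tau\asymp N\ge c$, and we label a character by the signs $\alpha(\gamma_1),\alpha(\gamma_2)$. Its momenta are
\[
\DD_\alpha=\{k\in(-\pi,\pi]^2:\ e^{ik\cdot\gamma}=\alpha(\gamma)\ \text{for all }\gamma\in\Gamma\}.
\]
They lie on a translate of the dual lattice, which has a fundamental cell of diameter at most $C/\ell$. We use this fact to bound Riemann sums by integrals.

Attach Grassmann variables $\Phi_x=(\bar H_x,H_x,\bar V_x,V_x)$ to the sites, with $\Phi_{x+\gamma}=\alpha(\gamma)\Phi_x$, and let
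\[
S_0=\sum_{x\in\Lambda}\big(\bar H_xH_x+\bar V_xV_x+\bar V_x\bar H_x+V_x\bar H_x+H_x\bar V_x+V_xH_x\big).
\]
The Berezin integral is normalized by $\int_\alpha D\Phi\,e^{S_0}=1$. For a bond $b$ let $\sigma_b$ be the product of its two spins. Let $E_b=\bar H_xH_{x+\mathbf e_1}$ if $b=\{x,x+\mathbf e_1\}$, and $E_b=\bar V_xV_{x+\mathbf e_2}$ if $b=\{x,x+\mathbf e_2\}$. The following identity is classical \cite{Sam,Ci}. We check the signs, because our tori are arbitrary.

\begin{lemma}\label{lem1}
Let $F$ be a polynomial in the bond variables, of degree at most one in each of them, and let $F_\alpha=\int_\alpha D\Phi\,e^{S_0}F(\{E_b\})$. Then
\[
2^{-|\Lambda|}\sum_\sigma F(\{\sigma_b\})=\frac12\sum_\alpha F_\alpha-F_\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $F$ be the product over a set $G$ of bonds. Both sides vanish unless all the degrees of $G$ are even. In that case $G$ has a homology class $[G]\in\Gamma/2\Gamma$, and the left side is $\varepsilon([G])$.

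Associate $\bar H,\bar V,H,V$ with the east, north, west and south half-edges at a site. Under $e^{S_0}$ the sites are independent, any two variables taken in this order have expectation $-1$, and $\langle\bar H\bar VHV\rangle=1=\langle\bar H\bar V\rangle\langle HV\rangle$. We may therefore split the vertices of degree four, and regard $G$ as a union of disjoint simple loops.

Follow a loop of period $\gamma$. Each step contributes the outgoing variable times the incoming one, with a minus sign for westward and southward steps. Moving the last variable to the front gives $-\alpha(\gamma)$. The sign of a step times the expectation at its endpoint is $-1$ for a turn from east to south or from south to east, and $+1$ in all other cases. So the loop has weight $-\alpha(\gamma)(-1)^{\text{rotation number}}$. This is $1$ for a contractible loop and $-\alpha(\gamma)$ for a non contractible one. Disjoint non contractible loops are parallel and have primitive period. Hence $F_\alpha=1$ if $[G]=0$, and $F_\alpha=-\alpha([G])$ otherwise. The claim follows from $\sum_\alpha\alpha([G])=0$ for $[G]\ne0$.
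\end{proof}

At $\lambda=0$ the lemma leads to the action $S_\beta=S_0+\sum_bt_bE_b$, where $t_b=t_i=\tanh\beta J_i$ for bonds in direction $i$. A quadratic form $\frac12\sum\Phi_x^TA(x,y)\Phi_y$ will be identified with its symbol $\sum_yA(0,y)e^{ik\cdot y}$. As in \cite{AGG}, we separate $\chi=(\bar H,H)$ from $\psi=(\bar V,V)$. The blocks of $S_\beta$ involving $\chi$ are
\[
A_{\chi\chi}=\begin{pmatrix}0&1+t_1e^{ik_1}\\-1-t_1e^{-ik_1}&0\end{pmatrix},\qquad A_{\psi\chi}=-A_{\chi\psi}^T=\begin{pmatrix}1&-1\\1&1\end{pmatrix}.
\]
The first is invertible for all $k$. Its Gaussian integral is $\prod_{k\in\DD_\alpha}(1+t_1e^{ik_1})=\exp O(|\Lambda|e^{-c\ell})$, as one sees by expanding the logarithm in $t_1$. The shift $\chi\to\chi-A_{\chi\chi}^{-1}A_{\chi\psi}\psi$ decouples the two fields and leaves for $\psi$ the symbol
\begin{equation}\label{Kb}
\begin{split}
K^\beta(k)&=i\begin{pmatrix}2t_1u^{-1}\sin k_1&t_2\sin k_2\\t_2\sin k_2&-2t_1u^{-1}\sin k_1\end{pmatrix}+\mu^\beta(k)\,\Omega,\\
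\mu^\beta(k)&=1+t_2\cos k_2-2u^{-1}(1+t_1\cos k_1),
\end{split}
\end{equation}
where $u=1+t_1^2+2t_1\cos k_1$ and $\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The number $\mu^\beta(0)=1+t_2-2/(1+t_1)$ has positive derivative in $\beta$ and vanishes at $\beta_0$. At the other three points of $\{0,\pi\}^2$ we have $\mu^\beta<0$. Hence $\det K^{\beta_0}$ is positive, except for a non degenerate zero at $k=0$.

We shall perturb around a family of nearby Gaussian integrals. Define the spaces of symbols
\[
\PP_0=\mathbb C\Omega,\qquad\PP_1=\{iS_1\sin k_1+iS_2\sin k_2\},\qquad\PP_2=\{q(\sin k_1,\sin k_2)\,\Omega\},
\]
where $S_1,S_2$ are symmetric matrices and $q$ is a quadratic form. For small $P\in\PP_1\oplus\PP_2$ and small $m$ we set
\[
K=K^{\beta_0}+P+m\Omega,\qquad D=\det K .
\]
Then $K=iS(k)+(\mu(k)+m)\Omega$, with $S$ symmetric and odd, and $\mu$ even and $O(|k|^2)$. Thus $D=(\mu+m)^2-\det S$. For $k\in[-\pi,\pi]^2$ and small $y\in\mathbb R^2$, and also for complex $P$ and $m$, it follows that
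\begin{equation}\label{D}
\begin{split}
\|K(k+iy)\|&\le C(|k|+|y|+|m|),\\
\re D(k+iy)&\ge c|k|^2+\re m^2-C|y|^2 .
\end{split}
\end{equation}
Moreover, for complex $k$ in the same region,
\begin{equation}\label{Q}
D(k)=Q(k)+m^2+O(|k|^4+|m||k|^2),
\end{equation}
with $Q$ a quadratic form independent of $m$.

Now let $P$ and $m$ be real, where $P$ real means that $S_1,S_2,q$ are. Then $Q$ is positive definite. There are unique $\mathsf v>0$ and $\omega$ such that $Q/\mathsf v^2$ is the form dual to $|x^\omega|^2$, and they are analytic in $P$. For $P=0$, Eq.\eqref{Kb} gives $\omega=2it_1/(1-t_1^2)=i\sinh(2\beta_0J_1)$.

Let $\Pf_\alpha=\int_\alpha D\psi\,e^{\frac12\psi K\psi}$. Our normalization makes this integral equal to $1$ for the symbol $-\Omega$, which corresponds to $t_1=t_2=0$. So a pair $\{k,-k\}$ contributes $D(k)$, and a momentum in $\{0,\pi\}^2$ contributes $-\mu(k)-m$. Therefore
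\begin{equation}\label{Pf}
\Pf_\alpha=\prod_{k\in\DD_\alpha}D(k)^{1/2}\quad(\alpha\ne\one),\qquad\Pf_\one=-m\prod_{k\in\DD_\one\setminus\{0\}}D(k)^{1/2}.
\end{equation}

\begin{lemma}\label{lem2}
Let $f_0=\frac12\int\log D(k)\frac{dk}{(2\pi)^2}$ and $M=m/\mathsf v$. For all tori,
\[
\Pf_\alpha=e^{f_0|\Lambda|}\,z_\alpha(M)\,\exp O\big(N(\ell^{-2}+|m|)e^{-c|m|\ell}\big).
\]
For $\alpha=\one$ this also holds after dividing by $m$ and letting $m\to0$.
\end{lemma}

The proof is in Appendix \ref{app}. We also need some properties of $z_\alpha$. Kronecker's limit formulas \cite{Si} give $z_{--}(0)=|\theta_3/\eta|$, $z_{-+}(0)=|\theta_4/\eta|$, $z_{+-}(0)=|\theta_2/\eta|$, $z_\one(0)=0$, and $\lim_{M\to0}|z_\one(M)/M|=\sqrt{|\Lambda|\im\tau}\,|\eta|^2$. Since $\im\tau\ge c$, the product expansions of these functions yield
\begin{equation}\label{zas}
z_{-\pm}(0)\asymp e^{\pi\im\tau/12},\qquad z_{+-}(0)\asymp e^{-\pi\im\tau/6}\asymp L^{-1}\lim_{M\to0}|z_\one(M)/M| .
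\end{equation}
If $N\le R$, then $|\Theta_\alpha(s)|\le C_Re^{-M^2s-c\ell^2/s}$ for $s\le\ell^2$. For $s\ge\ell^2$, Poisson summation gives $\Theta_\alpha(s)=e^{-M^2s}\big(1_{\{\alpha=\one\}}+O_R(\ell^2/s)\big)$. Hence
\begin{equation}\label{zb}
|z_\alpha(M)|\le C_R,\qquad|z_\one(M)|\le C_R|M|\ell,
\end{equation}
and $|z_\alpha(M)|\to1$ as $|M|\ell\to\infty$.

\section{The interacting model}\label{sec3}

\subsection{Effective potentials and their norms}

A \emph{letter} is an expression $\nabla^a\psi_{x,i}$, where $x\in\mathbb Z^2$ is its base point, $\nabla$ is the forward difference, and $a$ is a multi-index with $|a|\le3$. A \emph{monomial} $\Psi$ is a product of an even number of letters, possibly zero. We denote by $\diam\Psi$ the diameter of the set of its base points in the sup norm, which is the norm we use for lattice points. For $\rho\ge1$ let
\[
\wt_\rho(\Psi)=\rho^2e^{\kappa\diam\Psi/\rho}\prod_{\text{letters of }\Psi}h\,\rho^{-1/2-|a|}.
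\]
The constants $\kappa\le1$ and $h\ge2$ are fixed below.

A \emph{potential} $F$ is the formal sum of all the translates of a density $\sum_\Psi c_\Psi\Psi$. Two densities define the same potential if they have the same constant term, and if the sums of their translates have the same antisymmetric kernels in the variables $\psi_{x,i}$. We set
\[
\|F\|_\rho=\inf\sum_\Psi|c_\Psi|\wt_\rho(\Psi),
\]
where the infimum is over the densities of $F$. This defines a Banach space, being a quotient of a weighted $\ell^1$ space by a closed subspace. The norm is the sum of the norms of the homogeneous parts. The constant term of $F$ is at most $\rho^{-2}\|F\|_\rho$ in absolute value. We write $\Sigma_\Lambda F$ for the sum over $x\in\Lambda$ of the translates of a density, with $\psi_{x+\gamma}=\alpha(\gamma)\psi_x$. This is a polynomial on the torus. The same definitions apply to the four-component field $\Phi$.

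The symbol of the quadratic part of $F$ satisfies $\hat F(-k)^T=-\hat F(k)$. Hence there are unique $\LL_dF\in\PP_d$ such that $\LL F=\LL_0F+\LL_1F+\LL_2F$ has the same Taylor polynomial of order two at $k=0$. We fix a norm $|\cdot|$ on each $\PP_d$.

\begin{lemma}\label{lem3}
Let $F$ have no constant term, and let $P\in\PP_d$. Then
\[
\|F\|_{\rho'}\le\frac{\rho'}\rho\|F\|_\rho\quad(\rho'\ge\rho),\qquad|\LL_dF|\le C\rho^{d-1}\|F\|_\rho,\qquad\|P\|_\rho\le C\rho^{1-d}|P| .
\]
If $\rho'\ge2\rho$, then
\begin{equation}\label{irr}
\|(1-\LL)F\|_{\rho'}\le C(\rho/\rho')^2\|F\|_\rho,\qquad\|(1-\LL_0)F\|_{\rho'}\le C\|F\|_\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi$ have $n\ge2$ letters and $e$ derivatives in total. Then
\begin{equation}\label{wt}
\wt_{\rho'}(\Psi)=(\rho'/\rho)^{2-n/2-e}\,e^{-\kappa(1/\rho-1/\rho')\diam\Psi}\,\wt_\rho(\Psi).
\end{equation}
This gives the first bound, and the third is clear. If $n=2$, then $\LL_d\Psi=0$ for $d<e$ and $|\LL_d\Psi|\le C(1+\diam\Psi)^{d-e}$ otherwise. This gives the second bound. The last inequality in Eq.\eqref{irr} follows from the others, so it remains to estimate $(1-\LL)\Psi$.

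We shall write differences of fields as telescopic sums along shortest lattice paths. This does not enlarge the rectangle spanned by the base points.

Let $n\ge4$. If $e\le1$, at least three letters carry no derivative, so two of them have the same component $i$. We write $\psi_{x,i}\psi_{y,i}=\psi_{x,i}(\psi_{y,i}-\psi_{x,i})$ and telescope. This produces at most $2\diam\Psi$ monomials, each with one more derivative. After at most two such steps all monomials have $e\ge2$, and the total $\rho$-weight has been multiplied by at most $(1+2\diam\Psi/\rho)^2$. The exponential in Eq.\eqref{wt} absorbs this factor, and the power of $\rho'/\rho$ is at most $-2$.

Let $n=2$. If $e\ge3$, Eq.\eqref{wt} suffices. Otherwise, summation by parts turns $\Psi$ into $\pm\psi_{x,i}\nabla^a\psi_{y,i'}$, with $|a|=e$ and $|x-y|\le\diam\Psi+2$. Telescope from $x$ to $y$ repeatedly, $3-e$ times. We obtain at most $C(1+\diam\Psi)^{3-e}$ monomials, each of which either has three derivatives or is of the form $\psi_{x,i}\nabla^{a'}\psi_{x,i'}$ with $|a'|\le2$. Applying $1-\LL$ to one of the latter gives a trigonometric polynomial vanishing to third order at $k=0$. This is a fixed finite combination of monomials with three derivatives. Thus
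\[
\|(1-\LL)\Psi\|_{\rho'}\le C\rho'^{-2}(1+\diam\Psi)^{3-e}e^{\kappa\diam\Psi/\rho'}\le C(\rho/\rho')^2\wt_\rho(\Psi).\qedhere
\]
\end{proof}

A \emph{propagator} is an antisymmetric kernel $g(x-y)=\int e^{ik\cdot(x-y)}\hat g(k)\frac{dk}{(2\pi)^2}$ on $\mathbb Z^2$. We also allow $\alpha$-periodic propagators, for which the integral is replaced, here and in $[g]_\rho$ below, by $|\Lambda|^{-1}\sum_{k\in\DD_\alpha}$. The periodization $\tilde g(x)=\sum_\gamma\alpha(\gamma)g(x+\gamma)$ has the same symbol as $g$ on $\DD_\alpha$. Put
\[
[g]_\rho=\rho\int(1+\rho|k|)^6\|\hat g(k)\|\frac{dk}{(2\pi)^2},\qquad|g|_\rho=\rho^{-1}\sum_xe^{\kappa|x|/\rho}\max_{|a|\le6}\rho^{|a|}\|\nabla^ag(x)\| .
\]
Let $\EE_g$ be the Gaussian expectation, and let $\Delta_g$ be the operator that contracts two letters with $g$. Thus $e^{\Delta_g}F=\EE_gF(\psi+\cdot)$.

The contraction of two letters is a scalar product in $L^2(\|\hat g\|dk;\mathbb C^2)$, of vectors whose norms are at most $[g]_\rho^{1/2}\rho^{-1/2-|a|}$. The Gram--Hadamard inequality and $\Pf^2=\det$ give
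\begin{equation}\label{gram}
|\EE_g\Psi|\le\prod_{\text{letters of }\Psi}[g]_\rho^{1/2}\rho^{-1/2-|a|}.
\end{equation}
The same bound holds if the letters belong to replicas $\psi^1,\dots,\psi^s$ with covariance $w_{ij}g$, where $w$ is positive semidefinite with unit diagonal.

We recall the forest formula \cite{BK,AR}. Let $\Delta^{ij}_g$ contract a letter of the replica $\psi^i$ with one of $\psi^j$. The $s$-th cumulant of an even polynomial $V(\psi+\cdot)$ under $\EE_g$ is the value at $g'=g$ of
\begin{equation}\label{tree}
\sum_{\mathcal T}\int d\mu_{\mathcal T}(w)\prod_{\{i,j\}\in\mathcal T}\Delta_g^{ij}\ \exp\Big(\sum_{i\le j}w_{ij}\Delta^{ij}_{g'}\Big)V(\psi^1)\cdots V(\psi^s)\Big|_{\psi^i=\psi}.
\end{equation}
Here $\mathcal T$ runs over the trees on $\{1,\dots,s\}$, and $\mu_{\mathcal T}$ is a probability measure on matrices $w$ as above. For a potential $V$ without constant term and \emph{two} propagators $g,g'$, we let $\RR(V;g,g')$ be the sum over $s\ge1$ of Eq.\eqref{tree} divided by $s!$. A density for it is obtained by summing over the translates of all the factors but the first.

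\begin{lemma}\label{lem4}
Suppose $|g|_\rho\le d$ and $[g']_\rho\le h^2/100$. Then $\|e^{\Delta_{g'}}V\|_{2\rho}\le C\|V\|_\rho$. There is $\nu_*=\nu_*(d)>0$ such that the following holds for $\|V\|_\rho\le\nu_*$, with constants depending only on $d$.

(i) The series $\RR(V;g,g')$ converges in $\|\cdot\|_{2\rho}$. It is analytic and Lipschitz in $V$, it is analytic in any parameter on which $g,g'$ depend analytically, and
\[
\|\RR(V;g,g')-e^{\Delta_{g'}}V\|_{2\rho}\le C\|V\|^2_\rho .
\]

(ii) Suppose also that $[g'']_\rho\le h^2/100$, and that $\rho^{1+|a|}\|\nabla^a(g'-g'')(x)\|\le\epsilon\,e^{\kappa|x|/(2\rho)}$ for all $x$ and $|a|\le6$. Then
\[
\|\RR(V;g,g')-\RR(V;g,g'')\|_{2\rho}\le C\epsilon\|V\|_\rho .
\]

(iii) If $g'=\tilde g$, then $\EE_{\tilde g}\,e^{\Sigma_\Lambda V(\psi+\cdot)}=e^{\Sigma_\Lambda\RR(V;g,\tilde g)(\psi)}$.

\noindent The same statements hold with $\kappa$ replaced throughout by any $\kappa'\in[0,\kappa]$.
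\end{lemma}

\begin{proof}
Insert in Eq.\eqref{tree} monomials $\Psi_1,\dots,\Psi_s$ with $n_1,\dots,n_s$ letters, and let $n=\sum n_i$. By Cayley's formula, the number of choices of the tree and of the letters on its lines is at most
\[
\sum_{\mathcal T}\prod_in_i^{\deg i}=n^{s-2}\prod_in_i\le(s-2)!\,10^{s-2}\prod_in_ie^{n_i/10}\qquad(s\ge2).
\]
The diameter of the set of all base points is at most $\sum_i\diam\Psi_i$ plus the total length of the tree lines. Summing over the translates, each tree line therefore gives $Cd\rho^2$, times $\rho^{-1/2-|a|}$ for each of its two letters. Any other letter either survives or is contracted with $g'$. By the definition of $\wt_{2\rho}$ and by Eq.\eqref{gram}, the two options together give at most $(h/\sqrt2+h/10)\rho^{-1/2-|a|}$. So every letter gives at most $0.81\,h\rho^{-1/2-|a|}$. Since $0.81\,e^{1/10}<0.9$, the $s$-th term of $\RR$ has norm at most $C(Cd)^{s-1}\|V\|_\rho^s$.

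For fixed degrees $n_i$ the sums converge absolutely after expanding all the derivatives, so the result does not depend on the chosen density. This proves the first claim and (i).

For (ii), interpolate linearly between $g'$ and $g''$ and differentiate. This singles out one loop line, in at most $n^2$ ways, and $n^2$ is absorbed by $0.9^n$. The growth $e^{\kappa|x|/(2\rho)}$ of this line is absorbed too, since $\wt_{2\rho}$ uses only half of the available exponential weight.

For (iii), apply the forest formula on the torus, and write each tree line as $\sum_\gamma\alpha(\gamma)g(\cdot+\gamma)$. Root the tree at $1$. The term $\gamma$, including its sign, is obtained by translating by $\gamma$ the subtree beyond that line. This leaves the loop lines and the surviving fields unchanged, up to the signs prescribed by $\alpha$-periodicity. So the sums over $\Lambda$ unfold into sums over $\mathbb Z^2$, with $g$ on the tree lines. This proves the identity for $zV$ as a power series in $z$, and both sides are analytic for $|z|\le1$.
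\end{proof}

We now split the propagator $-K^{-1}$. Let $\rho_j=16^{j+1}$ and $s_j=\rho_j^2-\rho_0^2$ for $j\ge0$, and put
\[
\hat g_j=-\operatorname{adj}K\int_{s_j}^{s_{j+1}}e^{-sD}ds,\qquad\hat g_{\ge j}=-K^{-1}e^{-s_jD},
\]
where $\operatorname{adj}K=DK^{-1}$. We add a superscript $m$ when the mass has to be displayed. Fix $c_0\le1$ and $\kappa$ small, and let $P,m$ be complex with $|m|\rho_j\le c_0$. Using Eq.\eqref{D} and shifting the contour by $2\kappa/\rho_j$, we find
\begin{equation}\label{gj}
\begin{split}
&\|\nabla^ag_j(x)\|\le C\rho_j^{-1-|a|}e^{-2\kappa|x|/\rho_j}\qquad(|a|\le6),\\
&[g_j]_{2\rho_j}+[g^0_{\ge j}]_{2\rho_j}\le C .
\end{split}
\end{equation}
If $\rho_j\le\ell$, then also $[\tilde g_j]_{2\rho_j}\le C$. Moreover, since $|x+\gamma|\ge|\gamma|-|x|$,
\begin{equation}\label{per}
\|\nabla^a(\tilde g_j-g_j)(x)\|\le C\rho_j^{-1-|a|}\,e^{-c\ell/\rho_j}\,e^{\kappa|x|/(4\rho_j)}.
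\end{equation}
We take $\kappa$ so small that $g_\chi=-A_{\chi\chi}^{-1}$, evaluated at $\beta_0$, decays like $e^{-3\kappa|x|}$. Every norm $[\,\cdot\,]_\rho$ met in this paper is bounded by a constant depending only on $J_1,J_2$. We fix $h$ so that $h^2/100$ exceeds all these constants. The threshold $\nu_*$ is the one corresponding to $g_\chi$ and to Eq.\eqref{gj}.

\subsection{Grassmann representation}

We adapt the argument of \cite{GGM,AGG}. For each $X$ choose a finite set of bonds whose vertices of odd degree form $X$. Then $\prod_{y\in X}\sigma_y$ is the product of the corresponding $\sigma_b$. Up to a constant per site, the interaction contributes to $e^{-\beta H}$ the product
\[
\prod_{X,x}\Big(1+\tanh(\beta\lambda v(X))\prod_{y\in X}\sigma_{x+y}\Big).
\]
Expand it, and call two factors adjacent if their sets of bonds meet. A polymer is a connected set of factors. Its activity is the product of the hyperbolic tangents, times the product of $\sigma_b$ over the bonds covered an odd number of times. Compatible polymers use disjoint bonds, so the resulting hard core partition function $\Xi(\{\sigma_b\})$ has degree at most one in each variable.

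We have $\sigma_b(1+t_b\sigma_b)=t_b+\sigma_b$ and $t_b+E_b=(t_b+(1-t_b^2)E_b)\,e^{t_bE_b}$. Lemma \ref{lem1} therefore gives
\begin{equation}\label{four}
\begin{split}
\ZZ^\varepsilon_\beta&=\frac12\sum_\alpha\ZZ_\alpha-\ZZ_\varepsilon,\\
\ZZ_\alpha&=A_0^{|\Lambda|}\int_\alpha D\Phi\,e^{S_\beta}\,\Xi\big(\{t_b+(1-t_b^2)E_b\}\big),
\end{split}
\end{equation}
where $A_0=2\cosh(\beta J_1)\cosh(\beta J_2)\prod_X\cosh(\beta\lambda v(X))$.

Regard the $E_b$ for a moment as commuting indeterminates. Measure a polynomial by the sum of its absolute coefficients, with weight $h_1^{2\,\rm degree}$, where $h_1$ is any fixed constant. A polymer made of $n$ factors has norm at most $(C|\lambda|)^n$, also for complex $\lambda$ and for complex $\beta$ near $\beta_0$. For small $\lambda$ the cluster expansion of $\log\Xi$ converges \cite{KP}. The clusters that contain a given factor and have $n$ factors in total, counted with multiplicity, contribute a norm at most $(C'|\lambda|)^n$. Their diameter is at most $Cn$. Those with $n\le c\ell$ are the same on the torus as on $\mathbb Z^2$. The monomials produced by the others can be lifted to $\mathbb Z^2$ with diameter at most $Cn$.

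Now impose $E_b^2=0$, and add $S_\beta-S_{\beta_0}$ to $\log\Xi$. We conclude that the integrand in Eq.\eqref{four} is $e^{S_{\beta_0}+\Sigma_\Lambda\tilde V}$. Here $\tilde V$ differs by $O(e^{-c\ell})$ from a potential $V$ that does not depend on the torus, is analytic in $(\beta,\lambda)$, and has norm $O(|\lambda|+|\beta-\beta_0|)$. These estimates are in the norm $\|\cdot\|_1$ with $h_1$ in place of $h$.

Next we perform the shift of $\chi$ that decouples $S_{\beta_0}$. Its kernel decays like $e^{-3\kappa|x|}$. So, for $h_1$ large, it maps this norm boundedly into $\|\cdot\|_1$, and it commutes with $\Sigma_\Lambda$. We then integrate out $\chi$ by Lemma \ref{lem4}, with propagator $g_\chi$, and compare the torus with the plane by part (ii). For any $P$ and $m$ the result is
\begin{equation}\label{start}
\ZZ_\alpha=e^{|\Lambda|(e_{-1}+O(e^{-c\ell}))}\int_\alpha D\psi\,e^{\frac12\psi K\psi+\Sigma_\Lambda\tilde V_0},\qquad\|\tilde V_0-V_0\|_2\le Ce^{-c\ell},
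\end{equation}
where
\[
V_0=W(\beta,\lambda)-P-m\Omega .
\]
The number $e_{-1}$ and the potential $W$ do not depend on the torus, and $W$ has no constant term. The potential $W$ is analytic in $(\beta,\lambda)$ with values in $\|\cdot\|_2$. At $\lambda=0$ the integration is Gaussian, so that $W(\beta,0)=K^\beta-K^{\beta_0}$.

\subsection{Renormalization group analysis in the plane}

Define constants $e_j$, and potentials $V_j$ without constant term, by
\begin{equation}\label{flow}
e_j+V_{j+1}=\RR(V_j;g_j,g_j).
\end{equation}

\begin{lemma}\label{lem5}
There are $r_0,\lambda_0>0$ and, for $|\lambda|<\lambda_0$, real analytic functions $\beta_c(\lambda)$ and $P(\lambda)$ and a number $\zeta(\lambda)\asymp1$, with the following properties. We have $\beta_c(0)=\beta_0$, $P(0)=0$ and $0<r_0\zeta\le c_0$. If $\beta=\beta_c+\delta$, $m=\zeta\delta$ and $|\delta|\rho_j\le r_0$, then
\begin{equation}\label{Vj}
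\|V_j\|_{2\rho_j}\le\min\{\nu_*/2,\ C\nu_j\},\qquad\nu_j:=\rho_j^{-2}+|\delta| .
\end{equation}
\end{lemma}

\begin{proof}
In this proof constant terms are discarded. We Wick order with the massless propagator, setting $U_j=e^{\Delta_{g^0_{\ge j}}}V_j$. Then Eq.\eqref{flow} becomes $U_{j+1}=U_j+G_j(U_j,m)$, where
\[
G_j(U,m)=e^{\Delta_{g^0_{\ge j+1}}}\RR\big(e^{-\Delta_{g^0_{\ge j}}}U;\,g^m_j,g^m_j\big)-U .
\]
By three applications of Lemma \ref{lem4}, $G_j$ is a bounded analytic function of $(U,m,P)$ with values in $\|\cdot\|_{8\rho_j}$, for $\|U\|_{\rho_j}$ small and $|m|\rho_j\le c_0$. Its linear part in $U$ is $(e^{\Delta_{g_j^m-g_j^0}}-1)U$. This vanishes at $m=0$, and it depends only on the part $U^{\ge4}$ of degree at least four. By the Schwarz lemma in $m$,
\begin{equation}\label{G}
\|G_j(U,m)\|_{8\rho_j}\le C|m|\rho_j\|U^{\ge4}\|_{\rho_j}+C\|U\|^2_{\rho_j}.
\end{equation}
The initial value is $U_0=\II:=e^{\Delta_{g^0_{\ge0}}}(W-P-m\Omega)$, which is analytic with values in $\|\cdot\|_4$. Since $\|V_j\|_{2\rho_j}\le C\|U_j\|_{\rho_j}$, it suffices to estimate $U_j$.

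\medskip\noindent\emph{The critical point.} Let $m=0$. Consider the Banach space of sequences $U=(U_j)_{j\ge0}$ with norm $\|U\|=\sup_j\rho_j^2\|U_j\|_{\rho_j}$. Writing $G_i=G_i(U_i,0)$, we solve the equations
\begin{equation}\label{fp}
\begin{split}
U_j&=(1-\LL)\Big(\II+\sum_{i<j}G_i\Big)-\LL\sum_{i\ge j}G_i\qquad(j\ge0),\\
0&=\LL\Big(\II+\sum_{i\ge0}G_i\Big)
\end{split}
\end{equation}
for the unknowns $(U,P,\beta)$. By Eq.\eqref{G} and Lemma \ref{lem3},
\begin{align*}
\|(1-\LL)G_i\|_{\rho_j}&\le C(\rho_i/\rho_j)^2\rho_i^{-4}\|U\|^2&&(i<j),\\
\|\LL G_i\|_{\rho_j}&\le C(\rho_i/\rho_j)\,\rho_i^{-4}\|U\|^2&&(i\ge j).
\end{align*}
Also $\|(1-\LL)\II\|_{\rho_j}\le C\rho_j^{-2}\|\II\|_4$. So the right sides of Eq.\eqref{fp} are bounded analytic maps near $U=0$, $P=0$, $\beta=\beta_0$, $\lambda=0$, and the sums over $i$ are $O(\|U\|^2)$.

This point is a solution. The differential of the system there, with respect to $(U,P,\beta)$, is triangular. One diagonal block is the identity on $U$. The other is
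\[
(P',\beta')\mapsto-P'+\beta'\,\LL\,\partial_\beta K^\beta\big|_{\beta_0}\in\PP_0\oplus\PP_1\oplus\PP_2,
\]
which is invertible because $\partial_\beta\mu^\beta(0)>0$. The implicit function theorem gives an analytic solution $(U,P,\beta_c)$ for small $\lambda$, and by uniqueness it is real for real $\lambda$. Eq.\eqref{fp} implies $U_0=\II$ and $U_{j+1}=U_j+G_j$. So this solution is the flow \eqref{flow} at $\delta=0$, and it satisfies
\begin{equation}\label{crit}
\|U_j\|_{\rho_j}\le C|\lambda|\rho_j^{-2}.
\end{equation}

\medskip\noindent\emph{The choice of $\zeta$.} Keep $P=P(\lambda)$, and let $\beta=\beta_c+\delta$ and $m=\zeta\delta$, with $\zeta$ arbitrary for now. Write $U_j(\delta)$ and $\II(\delta)$ for the resulting potentials, and $\GG_j(\delta)=G_j(U_j(\delta),\zeta\delta)$. A dot denotes the derivative at $\delta=0$. These derivatives are affine in $\zeta$. By Eqs.\eqref{G} and \eqref{crit} and Cauchy's estimates,
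\[
\|\dot\GG_j\|_{8\rho_j}\le C|\lambda|\rho_j^{-2}\big(\|\dot U_j\|_{\rho_j}+|\zeta|\rho_j\big).
\]
Since $\dot U_j=\dot\II+\sum_{i<j}\dot\GG_i$, the first bound of Lemma \ref{lem3} and induction give $\|\dot U_j\|_{\rho_j}\le C(1+|\zeta|)\rho_j$ for small $\lambda$. Therefore
\begin{equation}\label{dot}
|\LL_0\dot\GG_j|\le C|\lambda|(1+|\zeta|)\rho_j^{-2}.
\end{equation}
We also have $\LL_0\dot\II=\big(\partial_\beta\mu^\beta(0)|_{\beta_0}-\zeta+O(\lambda)\big)\Omega$. Hence the affine equation
\begin{equation}\label{zeta}
\LL_0\dot\II+\sum_{j\ge0}\LL_0\dot\GG_j=0
\end{equation}
has a unique solution $\zeta=\partial_\beta\mu^\beta(0)|_{\beta_0}+O(\lambda)>0$. We fix this value.

\medskip\noindent\emph{The flow near the critical point.} We prove by induction on $j$ that, for suitable small $r_0$ and $B$ and for all complex $\delta$ with $|\delta|\le r_0/\rho_j$,
\begin{equation}\label{ind}
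\|U_j(\delta)\|_{\rho_j}\le B\rho_j^{-1},\qquad\|U^{\ge4}_j(\delta)\|_{\rho_j}\le B\rho_j^{-2}.
\end{equation}
In this step the constants do not depend on $r_0$ and $B$. Let $i<j$. By Eq.\eqref{G} and the inductive hypothesis, $\|\GG_i\|_{8\rho_i}\le B'\rho_i^{-2}$ on the disc of radius $r_0/\rho_i$, where $B'=C(r_0B+B^2)$. On the smaller disc $|\delta|\le r_0/\rho_j$, Cauchy's estimates give
\[
\|\GG_i(\delta)-\GG_i(0)\|_{8\rho_i}\le\frac{CB'}{\rho_i\rho_j},\qquad\|\GG_i(\delta)-\GG_i(0)-\delta\dot\GG_i\|_{8\rho_i}\le\frac{CB'}{\rho_j^2}.
\]
Consider
\[
U_j(\delta)-U_j(0)=\II(\delta)-\II(0)+\sum_{i<j}\big(\GG_i(\delta)-\GG_i(0)\big).
\]
By the first of the two estimates and Eq.\eqref{irr}, its part of degree at least four has $\rho_j$-norm at most $C(r_0+B')\rho_j^{-2}$. For the same reason, its image under $1-\LL_0$ has $\rho_j$-norm at most $C(r_0+B')\rho_j^{-1}$. By the second estimate and Eq.\eqref{zeta}, its image under $\LL_0$ is
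\[
-\delta\sum_{i\ge j}\LL_0\dot\GG_i+O\big((r_0^2+B')\rho_j^{-2}\big).
\]
By Eq.\eqref{dot}, this too has $\rho_j$-norm at most $C(r_0+B')\rho_j^{-1}$.

Adding Eq.\eqref{crit}, we obtain Eq.\eqref{ind} with $C_1(|\lambda|+r_0+B')$ in place of $B$. Take $B=3C_1r_0$, then $r_0$ so small that $B'\le r_0$, and finally $\lambda_0\le r_0$. This closes the induction.

For small $r_0$, Eq.\eqref{ind} gives the bound $\nu_*/2$ in Eq.\eqref{Vj}. By the Schwarz lemma it also gives $\|U_j(\delta)-U_j(0)\|_{\rho_j}\le6C_1|\delta|$. Together with Eq.\eqref{crit}, this proves the other bound.
\end{proof}

From now on $P=P(\lambda)$, which determines $\omega(\lambda)$ and $\mathsf v$. We set $\mathfrak m=\zeta/\mathsf v$. We take $\delta$ real, with $|\delta|\le\delta_0$ and $\delta_0$ small, and $m=\zeta\delta$. Thus $M=m/\mathsf v$ is the mass in Theorem \ref{thm2}.

If $\delta=0$, the flow never stops, and we put $n_\delta=\infty$. Otherwise let $n_\delta$ be the largest $j$ with $|\delta|\rho_j\le r_0$. At this scale we use $g_{\ge n_\delta}$ instead of $g_{n_\delta}$ in Eq.\eqref{flow}, and we define $e_{n_\delta}$ accordingly. This is legitimate because $|m|\rho_{n_\delta}\asymp r_0$. Indeed, by Eq.\eqref{D}, $g_{\ge n_\delta}$ obeys the decay bound in Eq.\eqref{gj} with a smaller $\kappa'>0$ and a larger constant, while $[g_{\ge n_\delta}]_{2\rho_{n_\delta}}$ is bounded independently of $r_0$. Moreover $\|V_{n_\delta}\|_{2\rho_{n_\delta}}\le C|\delta|$, so Lemma \ref{lem4} applies if $\delta_0$ is small.

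In both cases $|e_j|\le C\rho_j^{-2}\nu_j$. Put $F_n=\sum_{-1\le j<n}e_j$, and let $F$ be the sum of all the $e_j$, $j\ge-1$. Then
\begin{equation}\label{tail}
|F-F_n|\le C\rho_n^{-2}\nu_n\qquad(n\le n_\delta).
\end{equation}
We set $f=F+f_0$. This will turn out to be the pressure.

\subsection{The torus and the zero mode inequality}

On the torus we start from Eq.\eqref{start} and iterate $\tilde e_j+\tilde V_{j+1}=\RR(\tilde V_j;g_j,\tilde g_j)$. The $\tilde V_j$ are potentials on $\mathbb Z^2$, so they can be compared directly with the $V_j$.

\begin{lemma}\label{lem6}
Let $n\le n_\delta$ and $\rho_n\le\ell$. Then $\|\tilde V_n-V_n\|_{2\rho_n}\le C\nu_ne^{-c\ell/\rho_n}$, and
\begin{equation}\label{Y}
\begin{split}
\ZZ_\alpha&=Y_\alpha\exp\Big(|\Lambda|F_n+O\big(|\Lambda|\rho_n^{-2}\nu_ne^{-c\ell/\rho_n}\big)\Big),\\
Y_\alpha&=\Pf_\alpha\ \EE_{\tilde g_{\ge n}}e^{\Sigma_\Lambda\tilde V_n}.
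\end{split}
\end{equation}
Here $\tilde g_{\ge n}$ is the $\alpha$-periodic propagator with symbol $\hat g_{\ge n}$. For $\alpha=\one$ and $m=0$, $Y_\alpha$ is defined by continuity.
\end{lemma}

\begin{proof}
Let $d_j=\|\tilde V_j-V_j\|_{2\rho_j}$. As long as $d_j\le\nu_*/2$, Lemmas \ref{lem3} and \ref{lem4} and Eq.\eqref{per} give
\[
d_{j+1}+\rho_j^2|\tilde e_j-e_j|\le C_*d_j+C\nu_je^{-c\ell/\rho_j},\qquad d_0\le Ce^{-c\ell}.
\]
Hence
\[
d_n\le CC_*^ne^{-c\ell}+C\sum_{j<n}C_*^{n-j}\nu_je^{-c\ell/\rho_j}.
\]
Now $\nu_j\le256^{n-j}\nu_n$ and $\ell/\rho_j=16^{n-j}\ell/\rho_n$, with $\ell/\rho_n\ge1$. The doubly exponential decay in $n-j$ dominates every exponential factor, and so $d_n\le C\nu_ne^{-c\ell/\rho_n}$. This is at most $C(\ell^{-2}+|\delta|)\le\nu_*/2$, so the iteration can be continued. In the same way, $\sum_{j<n}|\tilde e_j-e_j|\le C\rho_n^{-2}\nu_ne^{-c\ell/\rho_n}$.

If $\Pf_\alpha\ne0$, Eq.\eqref{Y} follows from Eq.\eqref{start} and Lemma \ref{lem4}(iii). In general, $Y_\alpha$ equals $\prod_{k\in\DD_\alpha}e^{-s_nD(k)}$ times the Berezin integral of $e^{\Sigma_\Lambda\tilde V_n}$ against the Gaussian weight with symbol $Ke^{s_nD}$. It is therefore continuous in $m$. On a fixed torus the reference mass $m$ in Eq.\eqref{start} can be varied slightly at fixed $\beta$, and the finitely many steps above are continuous in $m$. This gives the identity in the remaining case.
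\end{proof}

It remains to estimate $Y_\alpha$. When $\alpha(\gamma_1)=1$ and $m$ is small, the last propagator has range much larger than $\ell$, and for $\alpha=\one$ it may not exist. The next lemma covers these cases. For $0<\xi\le1$ let $l_\xi=1+\log(1/\xi)$ and $r=\xi/\ell+1/L$, and put
\[
\Pi_\alpha=\prod_{k\in\DD_\alpha,\ |k|\le1/\ell}\big(D(k)+r^2\big)^{1/2}\prod_{k\in\DD_\alpha,\ |k|>1/\ell}D(k)^{1/2}.
\]

\begin{lemma}\label{lem7}
If $\rho_nl_\xi\le\ell$, then for all $\alpha$
\begin{equation}\label{zero}
|Y_\alpha-\Pf_\alpha|\le\Pi_\alpha\Big(\exp\big(|\Lambda|\rho_n^{-2}\|\tilde V_n\|_{2\rho_n}\big)-1\Big).
\end{equation}
Moreover, with $C$ independent of $\xi$,
\begin{equation}\label{Pi}
\Pi_\alpha\le Ce^{C\xi N}\Pf_\alpha\quad(\alpha\ne\one),\qquad\Pi_\one\le Ce^{C\xi N}\Big(|m|+\frac1L\Big)\Big|\frac{\Pf_\one}m\Big| .
\end{equation}
\end{lemma}

The proof is given in Section \ref{sec4}.

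\subsection{Computation of the finite size corrections}

We evaluate $\ZZ_\alpha$ in three regimes, and then add the four terms.

\medskip\noindent\emph{The massive regime, $|m|\ell\ge1$.} Take $n=n_\delta$. Then $\rho_n\le r_0\zeta/|m|\le\ell$, $\rho_n\asymp1/|m|$ and $\nu_n\le C|m|$. The function $(|k|+|m|)^{-1}$ varies by a bounded factor on each momentum cell. So $[\tilde g_{\ge n}]_{2\rho_n}$ is bounded independently of $r_0$, and Eq.\eqref{per} holds for $g_{\ge n}$ with $\kappa'$. One more step of the comparison in Lemma \ref{lem6} gives
\[
\ZZ_\alpha=\Pf_\alpha\exp\big(|\Lambda|F+O(|\Lambda||m|^3e^{-c|m|\ell})\big).
\]
Since $|\Lambda|m^2=N(m\ell)^2$, Lemma \ref{lem2} yields
\begin{equation}\label{R1}
e^{-f|\Lambda|}\ZZ_\alpha=z_\alpha(M)\exp O\big(N(\ell^{-2}+|m|)e^{-c|m|\ell}\big).
\end{equation}

\medskip\noindent\emph{The antiperiodic regime, $m=0$ and $\alpha(\gamma_1)=-1$.} Take the largest $n$ with $\rho_n\le\ell$. All the momenta satisfy $|k|\ge\pi/\ell$, so $[\tilde g_{\ge n}]_{2\rho_n}\le C$. Let $\varphi$ be smooth, equal to $0$ near the origin and to $1$ for $|k|\ge\pi$. Then $\tilde g_{\ge n}$ is the periodization of the propagator $g$ with symbol $\varphi(\ell k)\hat g_{\ge n}(k)$. Integration by parts shows that $|g|_{2\rho_n}\le C$ when $\kappa$ is replaced by $0$. Since $\|\tilde V_n\|_{2\rho_n}\le C\ell^{-2}$, Lemma \ref{lem4} gives $Y_\alpha=\Pf_\alpha\exp O(|\Lambda|\ell^{-4})$. By Eqs.\eqref{tail} and \eqref{Y} and Lemma \ref{lem2},
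\begin{equation}\label{R2}
e^{-f|\Lambda|}\ZZ_\alpha=z_\alpha(0)\exp O(N\ell^{-2}).
\end{equation}

\medskip\noindent\emph{The soft regime, $|m|\ell\le1$.} Let $\ell/l_\xi$ be large, and take the largest $n$ with $\rho_n\le r_0\zeta\ell/l_\xi$. Then $n\le n_\delta$ and $\rho_nl_\xi\le\ell$. Moreover
\[
|\Lambda|\rho_n^{-2}\nu_n\le CE,\qquad E:=N\,l_\xi^4\,(\ell^{-2}+|m|).
\]
Since $|\Pf_\alpha|\le\Pi_\alpha$, Eqs.\eqref{tail}, \eqref{Y} and \eqref{zero} give $|e^{-F|\Lambda|}\ZZ_\alpha-\Pf_\alpha|\le\Pi_\alpha(e^{CE}-1)$. By Eq.\eqref{Pi} and Lemma \ref{lem2},
\begin{equation}\label{R3}
\big|e^{-f|\Lambda|}\ZZ_\alpha-z_\alpha(M)\big|\le C\,\bar z_\alpha\,e^{C\xi N}\big(e^{CE}-1\big),
\end{equation}
with $C$ independent of $\xi$. Here $\bar z_\alpha=z_\alpha(M)$ for $\alpha\ne\one$, and $\bar z_\one=(|m|+1/L)|z_\one(M)/M|$. At $m=0$, Eq.\eqref{zas} shows that $\bar z_\one\le Cz_{+-}(0)$.

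\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N\le R$. If $|m|\ell\ge1$, use Eq.\eqref{R1}. If $|m|\ell\le1$, use Eq.\eqref{R3} with $\xi=1$. By Eq.\eqref{zb}, in both cases
\[
|e^{-f|\Lambda|}\ZZ_\alpha-z_\alpha(M)|\le C_R(\ell^{-2}+|m|)e^{-c|m|\ell}.
\]
Inserting this in Eq.\eqref{four} gives the theorem with $f$ in place of $p(\beta)$. For fixed $\beta$, along square tori, $\frac12\sum_\alpha z_\alpha(M)-z_\one(M)$ tends to $1$, $\Is(\omega)$ or $2$, according as $M$ is negative, zero or positive. Hence $f=p(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $m=0$. By Eq.\eqref{four}, $\ZZ_{\beta_c}=\frac12(\ZZ_{--}+\ZZ_{-+}+\ZZ_{+-}-\ZZ_{++})$. We use Eq.\eqref{R2} for the first two terms and Eq.\eqref{R3} for the last two. This gives
\[
e^{-f|\Lambda|}\ZZ_{\beta_c}=\Is(\tau)\,e^{O(N\ell^{-2})}+O\big(z_{+-}(0)\,e^{C\xi N}(e^{CE}-1)\big).
\]
By Eq.\eqref{zas}, $z_{+-}(0)\le Ce^{-c_1N}\Is(\tau)$ for some $c_1>0$. Fix $\xi$ so that $C\xi\le c_1/4$; then $E\le CN\ell^{-2}$. For $\ell\ge\ell_0$, the ratio of the second term to the first is at most
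\[
CN\ell^{-2}\exp\big(-\tfrac34c_1N+CN\ell^{-2}\big)\le C'\ell^{-2},
\]
uniformly in $N$. Taking logarithms proves Eq.\eqref{main}, since $N\ell^{-2}=|\Lambda|\ell^{-4}$.

For the last assertion, fix $\gamma\in\mathbb Z^2\setminus\{0\}$ and consider tori with $\gamma_1=n\gamma$ and $N\to\infty$. We have $\im\tau=|\Lambda|/|\gamma_1^\omega|^2$. By Eqs.\eqref{main} and \eqref{zas}, all the limit points of $|\Lambda|^{-1}\log\ZZ_{\beta_c}$ are equal to $p(\beta_c)+\pi/(12n^2|\gamma^\omega|^2)+O(n^{-4})$. So $|\gamma^\omega|$ is determined by the partition functions, and it is invariant under every lattice symmetry of $H$. Invariance under the rotation by $\pi/2$ forces $\omega=i$. Likewise, invariance under $x_2\to-x_2$ forces $\re\omega=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\Gamma=\ell\mathbb Z\times L\mathbb Z$, so that $\tau=\omega L/\ell$. The matrix $T$ has dimension at most $e^{C\ell}$, its entries are nonnegative, and some power of it has positive entries. We have $\ZZ_{\beta_c}=\Tr T^L$. By the Perron--Frobenius theorem the limit in Eq.\eqref{strip} exists, and Theorem \ref{thm1} gives
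\begin{equation}\label{rplus}
\log\mathsf r_+=f\ell+\frac{\pi\im\omega}{12\,\ell}+O(\ell^{-3}).
\end{equation}

(a) Let $T_-$ be the restriction of $T$ to odd functions, and let $L\ge\ell$. By Eq.\eqref{four},
\[
2\Tr T_-^L=\ZZ_{\beta_c}-\ZZ^{+-}_{\beta_c}=\ZZ_{+-}-\ZZ_{++}.
\]
Use Eq.\eqref{R3} with $\xi=\ell^{-2}$. We obtain
\[
2\Tr T_-^L=e^{f\ell L}z_{+-}(0)\Big(1+O\big(e^{CL\ell^{-3}}(e^{CL\ell^{-3}\log^4\ell}-1)\big)\Big).
\]
Since $\mathsf r_-=\limsup_L|\Tr T_-^L|^{1/L}$, Eq.\eqref{zas} gives
\[
\log\mathsf r_-\le f\ell-\frac{\pi\im\omega}{6\,\ell}+C\ell^{-3}\log^4\ell .
\]
For the opposite bound take $L=\lfloor c\ell^3/\log^4\ell\rfloor$, with $c$ so small that the last bracket is at least $1/2$. Then $e^{C\ell}\mathsf r_-^L\ge\Tr T_-^L\ge\frac14e^{f\ell L}z_{+-}(0)$, and so
\[
\log\mathsf r_-\ge f\ell-\frac{\pi\im\omega}{6\,\ell}-C\ell^{-2}\log^4\ell .
\]
Comparison with Eq.\eqref{rplus} proves (a).

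(b) Here $\re\omega=0$ and the eigenvalues are real. Put $x_n(\ell)=\frac\ell{2\pi\im\omega}\log|\mathsf t_0/\mathsf t_n|\ge0$. Given $y>0$, let $L$ be even with $y_\ell=L\im\omega/\ell\to y$. By Theorem \ref{thm1} and Eq.\eqref{rplus},
\[
\sum_ne^{-2\pi y_\ell x_n(\ell)}=\frac{\Tr T^L}{\mathsf t_0^L}\longrightarrow e^{-\pi y/12}\Is(iy)=\sum_ne^{-2\pi yx_n},
\]
where the $x_n$ are the scaling dimensions of the Ising CFT \cite{Ca86}. By monotonicity in $y$ we may replace $y_\ell$ by $y$. The continuity theorem for Laplace transforms \cite[XIII.1]{Fe} gives vague convergence of the counting measures, and hence $x_n(\ell)\to x_n$.
\end{proof}

\section{Proof of the zero mode inequality}\label{sec4}

We prove Lemma \ref{lem7}. By continuity we may assume $m\ne0$, so that $D>0$.

Call $k\in\DD_\alpha$ \emph{soft} if $|k|\le1/\ell$. For such a momentum $k\cdot\gamma_1\in\pi\mathbb Z$ and $|k\cdot\gamma_1|\le1$, so $k\cdot\gamma_1=0$. Since also $k\cdot\gamma_2\in\pi\mathbb Z$, the soft momenta lie on a line through the origin, at integer multiples of $\pi/L$.

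Introduce complex variables $w_k=w_{-k}$ for the soft momenta. Let $g_w$ be the periodic propagator with symbol $\hat g_{\ge n}(k)/w_k$ at the soft momenta, and $\hat g_{\ge n}(k)$ at the others. Define
\[
I(w)=\Pf_\alpha\ \prod_{k\ \rm soft}w_k\ \cdot\ \EE_{g_w}\big(e^{\Sigma_\Lambda\tilde V_n}-1\big).
\]
Up to a factor independent of $w$, this is the Berezin integral of $e^{\Sigma_\Lambda\tilde V_n}-1$ against the Gaussian weight whose symbol is $w_kKe^{s_nD}$ at the soft momenta and $Ke^{s_nD}$ at the others. Hence $I$ is a \emph{polynomial} in $w$. Its value at $w\equiv1$ is $Y_\alpha-\Pf_\alpha$. By the maximum principle, it is enough to bound $|I(w)|$ when
\[
|w_k|=\big(1+r^2/D(k)\big)^{1/2}\ge1\qquad\text{for all soft }k .
\]

For such $w$ we have $|\Pf_\alpha\prod w_k|=\Pi_\alpha$. By Eq.\eqref{D}, $\|K^{-1}\|\le CD^{-1/2}$, and therefore
\[
\|\hat g_w(k)\|\le\frac C{|k|+r}\quad(k\text{ soft}),\qquad\|\hat g_w(k)\|\le\frac{Ce^{-cs_n|k|^2}}{|k|+1/\ell}\quad(\text{otherwise}).
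\]
The momenta that are not soft contribute at most $C$ to $[g_w]_{2\rho_n}$, by comparison with an integral. Since $r\ge1/L$ and $r\ge\xi/\ell$, the soft ones contribute at most
\[
\frac{C\rho_n}{\ell L}\sum_{0\le j\le L/\ell}\frac1{\pi j/L+r}\le\frac{C\rho_n}\ell\Big(\frac1{rL}+\log\Big(1+\frac\pi{r\ell}\Big)\Big)\le\frac{C\rho_nl_\xi}\ell\le C .
\]
These constants depend only on $J_1,J_2$, so $[g_w]_{2\rho_n}\le h^2$ by our choice of $h$. Expanding the exponential and applying Eq.\eqref{gram} to each term, we get
\[
\big|\EE_{g_w}(e^{\Sigma_\Lambda\tilde V_n}-1)\big|\le\exp\big(|\Lambda|(2\rho_n)^{-2}\|\tilde V_n\|_{2\rho_n}\big)-1 .
\]
This proves Eq.\eqref{zero}.

Finally, since $D(k)\ge c|k|^2$,
\[
\prod_{k\ {\rm soft},\ k\ne0}\Big(1+\frac{r^2}{D(k)}\Big)^{1/2}\le\prod_{j\ge1}\Big(1+\frac{Cr^2L^2}{j^2}\Big)\le e^{C'rL},\qquad rL=1+\xi N .
\]
For $\alpha=\one$, the momentum $k=0$ contributes to $\Pi_\one$ the factor
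\[
(m^2+r^2)^{1/2}\le(|m|+1/L)(1+\xi N).
\]
Together with Eq.\eqref{Pf}, these bounds give Eq.\eqref{Pi}. \qed

\appendix
\section{Asymptotics of the Gaussian partition functions}\label{app}

We prove Lemma \ref{lem2}. The signs agree by Eq.\eqref{Pf}. The estimates below are uniform in $m$, so we may assume $m\ne0$. From $\log D=\int_0^\infty(e^{-s}-e^{-sD})\,ds/s$ we get
\[
\log|\Pf_\alpha|-f_0|\Lambda|=-\frac12\int_0^\infty\Theta(s)\frac{ds}s,
\]
where, by Poisson summation,
\begin{equation}\label{two}
\Theta(s)=\sum_{k\in\DD_\alpha}e^{-sD(k)}-|\Lambda|\int e^{-sD(k)}\frac{dk}{(2\pi)^2}=|\Lambda|\sum_{\gamma\in\Gamma\setminus\{0\}}\alpha(\gamma)\,p_s(\gamma),
\end{equation}
and $p_s(x)=\int e^{ik\cdot x-sD(k)}\frac{dk}{(2\pi)^2}$.

Define $\Theta^{\rm c}$ and $p^{\rm c}_s$ in the same way from $D^{\rm c}=Q+m^2$, with the momenta ranging over the whole plane. Then $\Theta^{\rm c}(s)=\Theta_\alpha(\mathsf v^2s)$, with $\Theta_\alpha$ as in Eq.\eqref{z}. So it is enough to show that
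\begin{equation}\label{goal}
\int_0^\infty|\Theta-\Theta^{\rm c}|\,\frac{ds}s\le CN(\ell^{-2}+|m|)\,e^{-c|m|\ell}.
\end{equation}

\emph{The range $s\le1$.} For $x\ne0$ we may replace $e^{-sD}$ by $e^{-sD}-1$ in $p_s(x)$. A fixed shift of the contour then gives $|p_s(x)|\le Cse^{-c|x|}$. The Gaussian $p_s^{\rm c}$ obeys the same bound. This range contributes at most $C|\Lambda|e^{-c\ell}$, which is bounded by the right side of Eq.\eqref{goal}.

\emph{The range $1\le s\le\ell^2$.} In both $p_s(x)$ and $p_s^{\rm c}(x)$, shift $k$ to $k+iy$, with $y$ parallel to $x$ and $|y|=c(s^{-1/2}+|m|)$ for small $c$. By Eqs.\eqref{D} and \eqref{Q}, for $k\in[-\pi,\pi]^2$,
\[
\big|e^{-sD(k+iy)}-e^{-sD^{\rm c}(k+iy)}\big|\le C(s^{-1}+|m|)\,e^{-cs(|k|^2+m^2)}.
\]
Outside this square, $|e^{-sD^{\rm c}(k+iy)}|$ alone satisfies the same bound. Hence
\[
|p_s(x)-p^{\rm c}_s(x)|\le Cs^{-1}(s^{-1}+|m|)\,e^{-c|x|(s^{-1/2}+|m|)}.
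\]
The points of $\Gamma$ are $\ell$-separated, so the second formula in Eq.\eqref{two} gives
\[
|\Theta-\Theta^{\rm c}|\le C|\Lambda|\,s^{-1}(s^{-1}+|m|)\,e^{-c\ell/\sqrt s-c|m|\ell}.
\]
Its integral against $ds/s$ is bounded by the right side of Eq.\eqref{goal}.

\emph{The range $s\ge\ell^2$.} We use the first formula in Eq.\eqref{two}, and set $e^{-sD}=0$ outside $(-\pi,\pi]^2$. By Eqs.\eqref{D} and \eqref{Q}, for all real $k$,
\[
|e^{-sD(k)}-e^{-sD^{\rm c}(k)}|\le C(\ell^{-2}+|m|)\,s|k|^2e^{-cs(|k|^2+m^2)}.
\]
The integral of the right side against $ds/s$, over $s\ge\ell^2$, is at most
\[
C(\ell^{-2}+|m|)\,e^{-c\ell^2(|k|^2+m^2)}.
\]
Both the sum of $e^{-c\ell^2|k|^2}$ over the momenta and $|\Lambda|$ times its integral are at most $CN$. Since $e^{-c\ell^2m^2}\le Ce^{-c|m|\ell}$, Eq.\eqref{goal} follows. \qed

\end{document}
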